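# Almost every billiard orbit determines its polygonal table

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every polygon, rational or not, the sequence of sides hit by almost any single orbit determines the polygon up to similarity, or up to an affine map if it is right-angled. If the polygon is not right-angled, the cyclic order of the footpoints also determines it. For rational polygons that are not right-angled, order rigidity holds for every non-exceptional orbit. For right-angled polygons it fails: an L-shaped hexagon is order equivalent to uncountably many non-similar irrational octagons.

## 1. Introduction

A *polygon* is a compact region bounded by a simple closed polygonal curve, with no angle equal to $\pi$. Its boundary is oriented counterclockwise, with unit tangent $\tau$, and its sides are numbered in this order. We identify $\mathbb R^2$ with $\mathbb C$ and write $z\times z'=\det(z,z')$. A *chord* is a segment with endpoints on the boundary and all other points in the interior.

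The phase space $\Omega_P$ consists of the pairs $(x,\xi)$ where $x\in\partial P$ is not a vertex and $\xi\in S^1$ is inward, that is, $\tau\times\xi>0$. The billiard map $T$ preserves the measure $(\tau\times\xi)\,dx\,d\xi$. Throughout,
$$u_n=(x_n,\xi_n),\qquad v_n=(y_n,\eta_n)\qquad(n\ge0)$$
are infinite forward orbits in polygons $P$ and $Q$.

The *bounce sequence* of $u$ lists the numbers of the sides containing the $x_n$. The orbits have the *same order* if $x_k\in[x_l,x_m]\iff y_k\in[y_l,y_m]$ for all $k,l,m$, where brackets denote counterclockwise boundary arcs. If both footpoint sequences are also dense, $P$ and $Q$ are *order equivalent* [BT1].

Let $\Gamma$ be the group generated by the linear reflections in the directions of the sides of $P$. The polygon is *rational* if $\Gamma$ is finite, of order $2N$, and *right-angled* if $N=2$. The orbit $u$ is *non-exceptional* if no side, and no trajectory joining two vertices, has a direction in $\Gamma\xi_0$.

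**Definition.** The orbit $u$ is *typical* if either

- $P$ is irrational and $u$ is dense in $\Omega_P$; or
- $P$ is rational, $u$ is non-exceptional, and the billiard with directions in $\Gamma\xi_0$ is uniquely ergodic.

The second condition corresponds to "generic" in [BT1].

### Previous results

The main theorem of Bobok and Troubetzkoy [BT1, Theorem 5.3] concerns a *rational* $P$ and a typical $u$. It states that an order equivalent $Q$ is similar to $P$ if $N\ge3$, and affinely similar if $N=2$. They asked whether "non-exceptional" suffices (their Question 2), and whether non-similar irrational polygons can be order equivalent (Question 3). In [BT2] they proved the analogue for one bounce sequence, again for rational $P$ and with both footpoint sequences dense.

For arbitrary polygons, the best result I know is the Bounce Theorem of Duchin, Erlandsson, Leininger and Sadanand [DELS]. If the sets of *all* bounce sequences of $P$ and $Q$ coincide, then $P$ and $Q$ are similar, or right-angled and affinely equivalent. Those authors note that their proof uses essentially the whole set. Calderon, Coles, Davis, Lanier and Oliveira [C+] give reconstruction results from the same data.

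### New results

**Theorem A.** *In every polygon $P$, almost every orbit is typical. Let $u$ be typical. Suppose that a polygon $Q$ with the same number of sides has an orbit $v$ with the same bounce sequence as $u$. Then an affine map takes $P$ to $Q$, respecting the numbering. It is a similarity unless both polygons are right-angled.*

Nothing is assumed about $v$. Thus one forward sequence replaces the whole set in [DELS]; in particular, inclusion of the two sets suffices. Theorem A also removes both rationality and the density of $(y_n)$ from [BT2].

**Theorem B.** *Let $u$ and $v$ have the same order. Assume one of the following.*

1. *$P$ is irrational and $u$ is typical.*
2. *$P$ is rational with $N\ge3$, $u$ is non-exceptional, and $(y_n)$ is dense in $\partial Q$.*

*Then a similarity takes $P$ to $Q$ and each $x_n$ to $y_n$.*

Part 1 extends the main theorem of [BT1] to all irrational polygons. Part 2 removes unique ergodicity and answers Question 2 for $N\ge3$. The case $N=2$ has to be excluded.

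**Theorem C.** *The hexagon $[0,3]^2\setminus(2,3]^2$ has a typical orbit through which it is order equivalent to uncountably many pairwise non-similar irrational octagons.*

This answers Question 3 affirmatively. It also shows that Theorem 4.2, Proposition 5.1 and Theorem 5.3(2) of the arXiv version of [BT1] fail as stated when $N=2$. Section 6 locates the gap.

I do not settle the case of non-dense orbits in irrational polygons, beyond the counterexamples of Theorem C.

The main idea for irrational $P$ is to regard the direction of the trajectory in $Q$ as an invariant section of a flat bundle over the phase space of $P$. Section 2 shows that such a section cannot depend on position.

## 2. Invariant sections depend only on direction

Fix a finite set $\Sigma\subset\partial P$ containing the vertices. The components of $\partial P\setminus\Sigma$ are called *arcs*. For a segment $a$, let $\sigma_a$ be the linear reflection fixing its direction.

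**Theorem D.** *For each arc $a$, let $\rho_a\in O(d)$ satisfy $\rho_a^2=1$. Let $g:\Omega_P\to\mathbb R^d$ be bounded and measurable. Suppose that $g(Tw)=\rho_a g(w)$ almost everywhere, where $a$ contains the footpoint of $Tw$. Then there is $h:S^1\to\mathbb R^d$ such that, almost everywhere,*
$$g(x,\xi)=h(\xi),\qquad h(\sigma_a\xi)=\rho_a h(\xi).$$

For triangles and trivial $\rho_a$, this is the main step in OpenAI's recent proof of ergodicity [O], which builds on the Fourier framework of Forni and Moll [FM]. The proof below adapts the strategy of [O] to flat bundles over arbitrary polygons. A Lipschitz cutoff replaces the time averaging and two successive limits used there. No result of [O] is assumed.

**Proof.** Glue two copies of $P$ along the boundary and remove $\Sigma$. This gives an oriented flat surface $M$. Glue the two trivial $\mathbb C^d$-bundles by $\rho_a$ along each arc $a$, and pull the resulting flat unitary bundle back to the unit tangent bundle $SM$.

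Extend $g$ constantly along chords, on both copies. This gives a section $F$ that is parallel along almost every orbit of the geodesic flow $\Psi_t$. We may assume $|F|\le1$.

In flat coordinates $(z,\theta)$ put
$$\partial_+=e^{i\theta}\partial_z,\quad \partial_-=e^{-i\theta}\partial_{\bar z},\quad X=\partial_++\partial_-,\quad Y=i(\partial_+-\partial_-),\quad\nabla=(X,Y).$$
These operators are globally defined and commute, and $XF=0$ in distributions. Write $U_n$ for the $n$-th Fourier component of a section $U$ in $\theta$, and $|U|_z$ for its $L^2$ norm on the circle over $z$. Let $r$ be the distance to $\Sigma$. The set $\{r<s\}$ has area at most $Cs^2$. Constants $C$ depend only on $P$ and $\Sigma$.

*Step 1: an inequality.* Let $U$ vanish near $\Sigma$. Suppose that $U,V,\nabla U,\nabla V$ are square integrable over a neighbourhood of the support of $U$ in $M$. Integration by parts gives
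$$b_j:=\langle\partial_+U_j,\partial_+V_j\rangle=\langle\partial_-U_j,\partial_-V_j\rangle=\tfrac14\langle\nabla U_j,\nabla V_j\rangle .$$
The $b_j$ are summable. Since
$$(XU)_j=\partial_+U_{j-1}+\partial_-U_{j+1},\qquad (YU)_j=i(\partial_+U_{j-1}-\partial_-U_{j+1}),$$
we have
$$2|b_{j-1}-b_{j+1}|\le|\langle(XU)_j,(YV)_j\rangle|+|\langle(YU)_j,(XV)_j\rangle|.$$
Sum over $j=n+1,n+3,\dots$ and apply Cauchy–Schwarz on each circle:
$$|\langle\nabla U_n,\nabla V_n\rangle|\le2\int_M\big(|XU|_z|YV|_z+|YU|_z|XV|_z\big)\,dz.\tag{1}$$

*Step 2: smoothing.* Over $\{r>\varepsilon\}$, let $V$ be the convolution of $F$ in the position variable with a standard radial mollifier of radius $\varepsilon$, computed through the exponential map. Thus $V$ is an average of translates of $F$ by the measure-preserving maps $\exp(sX+tY)$, $s^2+t^2\le\varepsilon^2$. Smoothing commutes with $\nabla$ and with Fourier projections. With norms taken over $\{r>\varepsilon\}$, as $\varepsilon\to0$ we have
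$$|V|\le1,\quad XV=0,\quad |YV|\le C/\varepsilon,\quad \|V-F\|_2\to0,\quad\varepsilon\|YV\|_2\to0.$$
The two limits hold for every $L^2$ section $F$. Indeed, they are clear for smooth compactly supported sections, and the operators $F\mapsto V$ and $F\mapsto\varepsilon YV$ are uniformly bounded on $L^2$.

Multiply $V$ by a $1/\varepsilon$-Lipschitz function of $r$ that is $0$ for $r\le2\varepsilon$ and $1$ for $r\ge3\varepsilon$. Call the product $W$. Then $XW$ is supported in $\{r\le3\varepsilon\}$, and $|\nabla W|\le C/\varepsilon$. So (1) gives $\|\nabla W_n\|_2\le C$. As $W\to F$ in $L^2$, it follows that $\nabla F_n\in L^2$. Consequently
$$\|\nabla V_n-\nabla F_n\|_{L^2(r>\varepsilon)}\to0.\tag{2}$$

*Step 3: a cutoff that varies slowly along orbits.* Put $\delta=\varepsilon+\varepsilon\|YV\|_2$, so that $\delta\to0$. For $\omega\in SM$ define
$$\chi(\omega)=\min\Big\{1,\ \inf_t\Big(\frac{\varepsilon|t|}{\delta}+\frac{(r(\Psi_t\omega)-2\varepsilon)_+}{\varepsilon}\Big)\Big\},$$
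where $t$ ranges over the times at which $\Psi_t\omega$ is defined. Clearly $\chi=0$ on $\{r\le2\varepsilon\}$ and $|X\chi|\le\varepsilon/\delta$.

In the infimum it suffices to use $t=0$ and those $t$ for which $r\ge2\varepsilon$ between times $0$ and $t$. Such an orbit segment can be translated parallel to itself by any distance $s<\varepsilon$, and this changes $r$ by at most $s$. Hence $|Y\chi|\le1/\varepsilon$.

If $\chi(\omega)<1$, the orbit enters $\{r<3\varepsilon\}$ at a time $|t|<\delta/\varepsilon$. It then lies in $\{r<4\varepsilon\}$ at a time $k\varepsilon$, with $k$ an integer and $|k|\le\delta/\varepsilon^2$. Since the flow preserves measure, $\{\chi<1\}$ has measure at most $C\delta$.

Let $U=\chi V$. Then $U\to F$ in $L^2$, and
$$\|XU\|_2\le C\varepsilon/\sqrt\delta,\qquad\|YU\|_2\le C\sqrt\delta/\varepsilon,\qquad\|YV\|_2\le\delta/\varepsilon .$$
Applying (1) to $(U,U)$ and to $(U,V)$ gives
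$$\|\nabla U_n\|_2\le C,\qquad|\langle\nabla U_n,\nabla V_n\rangle|\le C\sqrt\delta .$$
The first bound implies $\nabla U_n\to\nabla F_n$ weakly. The second, with (2), then gives $\|\nabla F_n\|_2^2=0$.

This holds for every $n$, so $F(z,\xi)=h(\xi)$ on the connected interior of $P$. The relation for $h$ follows from that for $g$. ∎

If $P$ is irrational, $\Gamma$ contains an irrational rotation. Theorem D, applied to the indicator of an invariant set with $\rho_a=1$, therefore shows that $T$ is ergodic. So almost every orbit is dense. If $P$ is rational, only countably many directions are exceptional, and almost every direction is uniquely ergodic [KMS]. This proves the first assertion of Theorem A.

## 3. Limit trajectories in $Q$

Assume the hypotheses of Theorem A (the *code case*) or Theorem B (the *order case*). Let $\Theta=S^1$ if $P$ is irrational, and $\Theta=\Gamma\xi_0$ otherwise. Let $\Omega\subset\Omega_P$ be the set of points with direction in $\Theta$. Every tail of $u$ is dense in $\Omega$. For rational $P$ this is the minimality of non-exceptional directions [MT].

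We choose $\Sigma$, and a side $a'$ of $Q$ for each arc $a$, so that
$$x_n\in a\ \Longrightarrow\ y_n\in a'.$$
In the code case, $\Sigma$ is the set of vertices.

In the order case, $x_n\mapsto y_n$ is injective and preserves cyclic order. For each vertex $q$ of $Q$, add to $\Sigma$ the point of $\partial P$ that cuts $\{x_n\}$ where $q$ cuts $\{y_n\}$. By monotonicity, $\varphi(x)=\lim_{x_n\to x}y_n$ exists outside a countable set $Z$, and $\varphi$ is continuous and injective there. If $(y_n)$ is dense, $\varphi$ is a homeomorphism $\partial P\to\partial Q$ with $\varphi(x_n)=y_n$.

Call $w\in\Omega$ *forward regular* if its forward orbit is infinite and avoids $\Sigma$. Define *backward regular* similarly, and say *regular* if both hold. On each segment $a\times\{\xi\}$, all but countably many points are regular.

For $w\in\Omega$ based on an arc $a$, let $K(w)$ be the set of limits of $v_{n_j}$ along sequences $n_j\to\infty$ with $u_{n_j}\to w$. This set is nonempty, and $K$ has closed graph. Each $(y,\eta)\in K(w)$ has $y\in a'$ and $\eta$ weakly inward at $a'$.

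**Lemma 1.** *Let $(y,\eta)\in K(w)$. As long as the forward or backward orbit of $w$ avoids $\Sigma$, there are $(y^k,\eta^k)\in K(T^kw)$ and real $t_k$ with*
$$R_ky^k=y+t_k\eta,\qquad dR_k\,\eta^k=\eta.\tag{3}$$
*Here $R_k$ is an isometry of determinant $(-1)^k$ that depends only on the arcs visited up to time $k$. If $w$ is forward (backward) regular, then $t_k\to+\infty$ as $k\to+\infty$ ($t_k\to-\infty$ as $k\to-\infty$).*

*In either case $\eta=:g(w)$ depends only on $w$. The function $g$ is continuous on its domain, and $g(Tw)=\sigma_{a'}g(w)$ when $Tw$ is based on $a$. If $u_n$ is forward regular, then $g(u_n)=\eta_n$.*

**Proof.** Pass to a subsequence along which each $v_{n_j+k}$ converges. Let $R_k$ be the product of the reflections that unfold $Q$ along the sides visited. Unfolded trajectories are straight, which gives (3).

A sufficiently short trajectory in $Q$ meets at most two sides, which are adjacent, so it has a bounded number of reflections. Hence there are $k_0$ and $\ell_0>0$ such that any $k_0$ consecutive chords have total length at least $\ell_0$. This gives the divergence of $t_k$.

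For two elements of $K(w)$, (3) gives
$$|y+t_k\eta-\tilde y-\tilde t_k\tilde\eta|\le\operatorname{diam}Q,$$
which forces $\eta=\tilde\eta$. The same comparison applies to $v_n$ and an element of $K(u_n)$. Continuity follows from the closed graph, and equivariance from (3). ∎

**Lemma 2.** *Suppose that $\xi$ is parallel to no side and to no chord joining two points of $\Sigma$. Join two arcs when a chord parallel to $\xi$ connects them. The resulting graph is connected.*

**Proof.** The chord parallel to $\xi$ through an interior point has at least one end on an arc. Assign to the point the graph component of that arc. This map is well defined, locally constant and onto, and the interior of $P$ is connected. ∎

## 4. Irrational polygons

**Proposition 3.** *Let $P$ be irrational. After applying an isometry to $Q$, we have $g(x,\xi)=\xi$ at every forward regular point, and each $a'$ is parallel to $a$.*

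**Proof.** Apply Theorem D with $\rho_a=\sigma_{a'}$. We obtain $g(x,\xi)=h(\xi)$ almost everywhere, with $|h|=1$. Some product $\sigma_a\sigma_b$ is a rotation by an angle $\alpha\notin\pi\mathbb Q$, so $h(e^{i\alpha}\xi)=e^{i\beta}h(\xi)$ for some $\beta$. Thus $h$ has only one nonzero Fourier coefficient: $h(\xi)=c\,\xi^n$. By continuity, $g(x,\xi)=c\,\xi^n$ at every forward regular point.

The half circle of directions inward at $a$ is mapped into a closed half circle, so $|n|\le1$. If $n=0$, every $a'$ is parallel to $c$. Then every $R_k$ preserves the coordinate in direction $c$, and (3) makes $y^k$ unbounded, which is impossible.

So $h$ is a linear isometry with $h\sigma_a=\sigma_{a'}h$. Apply $h^{-1}$ to $Q$. ∎

The rest of this section does not use the orientation of $\partial Q$. A *dilation* is a map $z\mapsto sz+b$ with $s\in\mathbb R\setminus\{0\}$. It is determined by its values at two points.

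**Proof of Theorem A for irrational $P$.** Let $p_i$ and $q_i$ be corresponding vertices. We claim that $p_j-p_i$ is parallel to $q_j-q_i$ whenever $q_iq_j$ is a side or a diagonal of $Q$. For sides this is Proposition 3.

For a diagonal, let $\gamma$ be the part of $\partial P$ from $p_i$ to $p_j$, and let $\gamma'$ be the corresponding part of $\partial Q$. Take any $\xi$ with $(p_j-p_i)\times\xi>0$. Choose a line of direction $\xi$ that separates $p_i$ from $p_j$ and misses all vertices. Its crossings with $\gamma$, counted with the sign of $\tau\times\xi$, sum to $1$. Positive crossings are initial points of chords of direction $\xi$, and negative crossings are terminal points. So some such chord starts on $\gamma$ and ends off $\gamma$. After a small parallel shift, its initial point $w$ is forward regular.

Take $u_{n_l}\to w$ with $n_l\to\infty$. Then $\eta_{n_l}\to\xi$. For large $l$, the chord from $y_{n_l}$ to $y_{n_l+1}$ starts on $\gamma'$ and ends off $\gamma'$, so it crosses $q_iq_j$ from the side of $\gamma'$. Hence $(q_j-q_i)\times\xi$ does not change sign on the half circle $\{(p_j-p_i)\times\xi>0\}$. This proves the claim.

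Triangulate $Q$ by diagonals. By the claim, for each triangle $q_iq_jq_k$ there is a dilation taking $p_i,p_j,p_k$ to $q_i,q_j,q_k$. Adjacent triangles give the same dilation. So one dilation takes every $p_i$ to $q_i$. ∎

**Proof of Theorem B(1).** Put $B=\partial P\setminus(Z\cup\Sigma)$. If a chord has ends $x,x'\in B$, then $\varphi(x')-\varphi(x)$ is parallel to $x'-x$. For forward regular chords this follows from Proposition 3 and (3). For the others it follows by continuity.

Consider a chord joining arcs $a$ and $b$. Choose intervals $I\subset a$ and $I'\subset b$ around its ends, so small that every point of $I$ is joined to every point of $I'$ by a chord. Fix $x\in I\cap B$ and $x'\in I'\cap B$, and let $G$ be the dilation that agrees with $\varphi$ at $x$ and $x'$.

For $z\in I'\cap B$, both $\varphi(z)$ and $G(z)$ lie on the line containing $b'$, and on the line through $\varphi(x)$ parallel to $z-x$. These lines are transverse. So $\varphi=G$ on $I'\cap B$, and symmetrically on $I\cap B$.

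Every point of an arc is an end of such a chord. Thus $\varphi$ is given by a single dilation on each arc, and by Lemma 2 it is the same dilation $G$ on all arcs. Taking closures gives $G(\partial P)\subset\partial Q$. Both are Jordan curves, so they are equal. Hence $(y_n)$ is dense and $\varphi=G$ everywhere. ∎

## 5. Rational polygons

Let $P$ be rational and $u$ non-exceptional. We use the following standard facts [MT].

- The set $\Theta$ has one element in each of the $2N$ open sectors between the mirrors of $\Gamma$. So $N$ of its elements are inward at each side.
- On $\Omega$, the map $T$ is an interval exchange preserving the *flux* $(\tau\times\xi)\,dx$. Every half-infinite orbit is dense.
- The points whose forward orbit ends at a vertex are dense, and likewise for backward orbits.
- Given an open interval in $\Omega$, all but finitely many points reach it within a bounded number of steps.

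In both the code case and the order case, no $x_n$ lies in $\Sigma$. The next two lemmas adapt the non-crossing arguments of [BT1, BT2].

**Lemma 4.** *Let $x<\tilde x$ lie in one arc $a$. If $(y,\eta)\in K(x,\xi)$ and $(\tilde y,\tilde\eta)\in K(\tilde x,\xi)$, then $y\le\tilde y$ in $a'$.*

**Proof.** The order case is immediate. In the code case, take $u_m$ and $u_n$ close to $(x,\xi)$ and $(\tilde x,\xi)$, with $m,n$ large. Both have direction exactly $\xi$.

While two parallel trajectories hit the same sides, the trapezoids between them contain no vertex, because $P$ is simply connected. But some trajectory between $x$ and $\tilde x$ ends at a vertex in the future, and some trajectory does so in the past. Hence the bounce sequences of $u_m$ and $u_n$ differ within a bounded time in both directions.

Glue copies of $P$ successively along the sides in their maximal common block containing time $0$. This gives an abstract closed disc. The two trajectories are disjoint cross-cuts of it, with ends on four different boundary edges.

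Do the same with $Q$. The four ends have the same cyclic order, so the two pairs are unlinked. The cross-cuts unfold to straight segments, so they meet at most once, and transversally. Being unlinked, they are disjoint. The order in which disjoint cross-cuts meet the glued side of time $0$ is determined by the edges containing their ends. Hence $y_m<y_n$. Now pass to the limit. ∎

**Lemma 5.** *Let $I$ be an open interval in an arc $a$, and let $\xi\in\Theta$ be inward. Suppose that for every $x\in I$, all elements of $K(x,\xi)$ have the same direction $g(x,\xi)$. Then $g$ is constant on $I\times\{\xi\}$ and strictly inward at $a'$.*

**Proof.** Choose $(y(x),\eta(x))\in K(x,\xi)$. Then $y$ is monotone and $\eta$ is continuous.

Fix a regular point $(x,\xi)$ and $k\in\mathbb Z$. For $\tilde x>x$ close to $x$, the two orbits visit the same arcs up to time $k$, and their order along the arc is reversed at each step. Mark the quantities belonging to $\tilde x$ with a tilde. Lemma 4 gives
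$$(-1)^k(\tilde y^k-y^k)\times\tilde\eta^k\ge0.$$
By (3), this says $(\tilde y-y-t_k\eta)\times\tilde\eta\ge0$. Hence $t_k\,(\eta\times\tilde\eta)\le|\tilde y-y|$.

Use one large positive and one large negative $k$, and argue symmetrically for $\tilde x<x$. For each $\varepsilon>0$ we obtain
$$|\eta(\tilde x)-\eta(x)|\le\varepsilon|y(\tilde x)-y(x)|\quad\text{for all $\tilde x$ near }x.$$
Enumerate the non-regular points. Near the $j$-th one, continuity gives $|\eta(\tilde x)-\eta(x)|\le\varepsilon2^{-j}$.

By Cousin's lemma, any compact subinterval of $I$ can be partitioned into finitely many intervals, each contained in the chosen neighbourhood of one of its endpoints. Summing, the values of $\eta$ at the two ends of the subinterval differ by at most $\varepsilon(|a'|+2)$. So $\eta$ is constant. Finally, some $u_n$ lies in $I\times\{\xi\}$, and $g(u_n)=\eta_n$ is strictly inward. ∎

**Where Lemma 5 applies.** In the order case, its hypothesis holds whenever the chord from $(x,\xi)$ ends at a non-vertex $x'$, since the direction is then that of $\varphi(x')-\varphi(x)$. So $g$ is locally constant outside a finite subset of $\Omega$.

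If $\Sigma$ consists only of the vertices, as in the code case, every point of $\Omega$ is forward or backward regular. Then $g$ has a constant value $g(e,\xi)$ for each side $e$ and inward $\xi$. For outward $\xi$ put $g(e,\xi)=\sigma_{e'}g(e,\sigma_e\xi)$. By Lemmas 1 and 2, this value is independent of $e$. We obtain
$$h:\Theta\to S^1,\qquad g(x,\xi)=h(\xi),\qquad h(\sigma_e\xi)=\sigma_{e'}h(\xi).\tag{4}$$

**An invariant measure.** On each interval where $g$ is constant, let $m$ be the Stieltjes measure of the monotone function $x\mapsto y(x)\times g$. It measures the width of the corresponding beam in $Q$. This defines a finite measure on $\Omega$, and (3) shows that it is $T$-invariant.

The measure $m$ has no atoms. In the order case this holds because $\varphi$ is continuous. In the code case, an atom would be repeated along a half-infinite non-periodic orbit, contradicting finiteness.

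**Lemma 6.** *Let a vector $\hat e$ be assigned to each side vector $e$ of $P$. Suppose that for some $c>0$ and $h:\Theta\to S^1$,*
$$\hat e\times h(\xi)=c\,(e\times\xi)\qquad\text{for all $e$ and all }\xi\in\Theta.$$
*Then $\hat e=Ae$ for an invertible linear map $A$. If $N\ge3$, then $A$ is a similarity. If $N=2$, then $A$ keeps the two side directions perpendicular.*

**Proof.** Take independent $\zeta_1,\zeta_2\in\Theta$. The side vectors span the plane, so $h(\zeta_1)$ and $h(\zeta_2)$ are independent. Solving the two equations gives $\hat e=Ae$ with $A$ invertible.

Since $Ae\times A\xi=(\det A)(e\times\xi)$, we get $h(\xi)=(c/\det A)A\xi$. So $|A\xi|$ is constant on $\Theta$. If $N\ge3$, then $\Theta$ contains three pairwise non-parallel vectors, and these determine the quadratic form $|Az|^2$. If $N=2$, take the sides parallel to the axes. Then $\Theta=\{(\pm\alpha,\pm\beta)\}$ with $\alpha\beta\neq0$, so $A(1,0)\perp A(0,1)$. ∎

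### Proof of Theorem A for rational $P$

By unique ergodicity, $m$ is $c$ times the flux for some $c\ge0$. Write $y_{e,\xi}$ for the function $y$ on $e\times\{\xi\}$, and put $y_{e,\xi}=y_{e,\sigma_e\xi}$ for outward $\xi$. Then for all $\xi\in\Theta$,
$$y_{e,\xi}(x)\times h(\xi)=c\,(x\times\xi)+\kappa(e,\xi)$$
with constants $\kappa(e,\xi)$. These constants agree for sides joined by a chord of direction $\xi$. By Lemma 2, they do not depend on $e$.

Let the side $e$ end, and the side $f$ begin, at a vertex $p$. Let $q$ be the corresponding vertex of $Q$. Taking limits at $p$ gives
$$(y_{e,\xi}(p)-q)\times h(\xi)=(y_{f,\xi}(p)-q)\times h(\xi).\tag{5}$$
Since $h(\xi)$ is transverse to $e'$ and $f'$, one of the two limits equals $q$ exactly when the other does. The set of $\xi$ for which this happens is therefore invariant under $\sigma_e$ and $\sigma_f$.

This set contains every $\xi\in\Theta$ that is inward at both $e$ and $f$, because then the left side of (5) is $\le0$ and the right side is $\ge0$. The directions inward at both sides form a nonempty open sector bounded by mirrors of the finite group $\langle\sigma_e,\sigma_f\rangle$. This sector meets every orbit of that group in $\Theta$. Hence both limits equal $q$ for all $\xi$.

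It follows that $e'\times h(\xi)=c\,(e\times\xi)$ for corresponding side vectors. In particular $c>0$, and Lemma 6 finishes the proof. ∎

### Proof of Theorem B(2)

We replace unique ergodicity by an expanding map. The next lemma uses the variation estimate of Lasota and Yorke [LY].

**Lemma 7.** *Let $I$ be a bounded interval. Let $E:I\to I$, defined off a finite set, have finitely many affine branches with slopes $\pm\lambda$, where $\lambda>1$. Let $\nu$ be a finite non-atomic measure, positive on intervals. Suppose that for some $\lambda'>0$, we have $\nu(EJ)=\lambda'\nu(J)$ for every interval $J$ in a branch.*

*Then $\nu$ has a density $\rho$. Each set $\{\rho>t\}$ of positive measure contains an interval, up to a null set.*

**Proof.** Choose $k$ with $\lambda^k\ge6$, and put
$$Lf(y)=\lambda^{-k}\sum_{E^kx=y}f(x).$$
We apply $L$ to nonnegative step functions, taken modulo finite sets and extended by zero outside $I$. It preserves Lebesgue integrals. On each branch $J$ of $E^k$,
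$$\operatorname{Var}(f1_J)\le3\operatorname{Var}_Jf+2|J|^{-1}\textstyle\int_Jf.$$
Hence $\operatorname{Var}Lf\le\frac12\operatorname{Var}f+C\int f$ for some $C$.

For any interval $J\subset I$, let $f_n=L^n(1_J/|J|)$. For large $n$, this function has integral $1$, and its variation and supremum are at most $C_1=2C+1$. Divide $I$ into equal intervals $I_1,\dots,I_l$ of length at most $1/(2C_1)$. Then $\sum_i|I_i|\inf_{I_i}f_n\ge\frac12$, so
$$f_n\ge\frac1{2|I|}\quad\text{on at least one }I_i.\tag{6}$$
Thus, for all large $n$, the quantity
$$\int f_n\,d\nu=(\lambda'/\lambda)^{kn}\,\frac{\nu(J)}{|J|}$$
lies between two positive constants independent of $n$ and $J$. Therefore $\lambda'=\lambda$, and $\nu$ has a bounded density $\rho$ with $\rho\circ E=\rho$ almost everywhere.

Suppose that $S=\{\rho>t\}$ has positive measure. By invariance of $S$,
$$\int_{I\setminus S}f_n=\frac{|J\setminus S|}{|J|}.$$
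Choosing $J$ around a density point of $S$ makes this arbitrarily small. By (6), $\min_i|I_i\setminus S|=0$. ∎

*Step 1: $m$ is a multiple of the flux.* At most two unit vectors share a value of $\tau\times\xi$. As $N\ge3$, each side therefore has inward directions $\zeta_1,\zeta_2\in\Theta$ with
$$s_1:=\tau\times\zeta_1>s_2:=\tau\times\zeta_2.$$
Choose an interval $I$ in an arc such that $g$ is constant on each $I\times\{\zeta_i\}$. Let $\nu$ be the pullback of arc length to $I$ by $\varphi$. On $I\times\{\zeta_i\}$ we have $m=s_i'\nu$, with constants $s_i'>0$.

Let $E:I\to I$ be the first-hit map from $I\times\{\zeta_1\}$ to $I\times\{\zeta_2\}$. It has finitely many affine branches, each preserving both the flux and $m$. So Lemma 7 applies with $\lambda=s_1/s_2$ and $\lambda'=s_1'/s_2'$.

The iterates of any interval cover $\Omega$ up to a finite set. Hence $m$ has a $T$-invariant density with respect to the flux. A superlevel set of this density with positive measure meets $I\times\{\zeta_1\}$ in positive measure. By Lemma 7 it contains an interval up to a null set, so it has full measure. The density is therefore a constant $c>0$.

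*Step 2: $\varphi$ is affine on each side.* By Step 1, $\varphi$ is piecewise affine. Let $\dot\varphi$ be its derivative with respect to arc length. Consider a chord of direction $\xi\in\Theta$, and let $\eta$ be the direction of the segment joining the images of its ends. With finitely many exceptions,
$$\dot\varphi\times\eta=c\,(\tau\times\xi)\tag{7}$$
at the initial end. It also holds at the terminal end, since reflection changes the sign of both sides.

Let $x$ be any non-vertex of $P$, and choose $\zeta_1,\zeta_2$ as above for the side $e$ containing it. Consider the chord leaving $x$ in direction $\zeta_i$ and the chord arriving at $x$ in direction $\sigma_e\zeta_i$. Since $u$ is non-exceptional, at least one of them has its other end at a non-vertex. When this chord slides parallel to itself, its image direction varies continuously. Call that direction $\theta_i$ at $x$.

By (7), both one-sided derivatives of $\varphi$ at $x$ solve the same two equations
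$$z\times\theta_i=\pm c\,s_i\qquad(i=1,2),$$
where each sign depends only on which chord was chosen. Since $s_1\ne s_2$, the unit vectors $\theta_1,\theta_2$ are not parallel. So the one-sided derivatives agree.

*Step 3: conclusion.* Every vertex of $Q$ is now the image of a vertex of $P$. So $\Sigma$ consists only of the vertices, and (4) holds. Integrating (7) along each side gives the hypothesis of Lemma 6, with $\hat e$ the vector of the segment $\varphi(e)$. Hence $\varphi$ is the restriction of a similarity. ∎

## 6. Proof of Theorem C

Let $P_0=[0,3]^2\setminus(2,3]^2$. Unfolding preserves $\mathbb Z^2$, so irrational slopes are non-exceptional. By [KMS], we can choose an irrational slope $s\in(\frac12,2)$ that is uniquely ergodic. Let $\xi$ be the unit vector along $(1,s)$, and put
$$A=(2-1/s,\,3),\qquad B=(2,2),\qquad C=(3,\,2-s).$$
These points lie on a line of slope $-s$. The segment $AC$ divides $P_0$ into a convex pentagon $R$ and two right triangles.

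For $t\ge0$ define
$$B_t=B+t\xi,\qquad A_t=\frac{A+B_t}2+\frac{|A-B_t|}2\,\xi,\qquad C_t=\frac{C+B_t}2+\frac{|C-B_t|}2\,\xi .$$
Let $P_t$ be obtained from $R$ by replacing the side $AC$ with the path $A\,A_t\,B_t\,C_t\,C$. This path is a graph over $AC$ in direction $\xi$, so $P_t$ is a polygon. Since $A_0=(2,3)$ and $C_0=(3,2)$, the case $t=0$ is the original hexagon.

The leg $AA_t$ bisects the angle between $\xi$ and $B_t-A$. The leg $A_tB_t$ bisects the angle between $B_t-A$ and $-\xi$. So a ray of direction $\xi$ that enters the triangle $AA_tB_t$, and misses its vertices, hits one leg, runs parallel to $AB_t$, hits the other leg, and leaves in direction $-\xi$.

The median from $A_t$ has direction $\xi$ and bisects the middle segment of this path. Hence the entry and exit lines are symmetric about the line of that median. This line does not depend on $t$. The same statements hold for the triangle $B_tC_tC$.

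Let $u$ be a bi-infinite orbit in $P_0$ with directions in $\Gamma\xi$, starting on the bottom side. It is typical. It avoids $A$ and $C$, since an orbit through either point meets $B$. Two of its four directions are parallel to $AC$. So it leaves $R$ only in direction $\xi$, and returns in direction $-\xi$.

Let $\varphi_t:\partial P_0\to\partial P_t$ be the homeomorphism that fixes the other four sides of $R$ and slides the path over $AC$ in direction $\xi$. By the description above, the orbit in $P_t$ with the same initial condition coincides with $u$ inside $R$, and its footpoints are exactly $\varphi_t(x_n)$. They are dense and have the same order as $(x_n)$.

As $t$ increases, the direction of $B_t-A$ turns strictly towards $\xi$. So the angle of $P_t$ at $A$ increases continuously and strictly from $\pi$, and the same holds at $C$. For small $t>0$, the polygon $P_t$ is therefore an octagon. It is irrational for all but countably many $t$. Each similarity class occurs for at most eight values of $t$, because the angle at $A$ determines $t$. ∎

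**Remark.** The proof of [BT1, Lemma 3.3] assumes that the next footpoint depends continuously on a trajectory reflecting at a non-vertex. This fails when the outgoing chord grazes a reflex vertex, as it does at $A$ above. Step 2 in the proof of Theorem B(2) handles this possibility when $N\ge3$. When $N=2$, Theorem A recovers affine rigidity for typical orbits, provided that $\varphi$ matches the vertices of $P$ and $Q$ bijectively.

## References

- **[BT1]** J. Bobok and S. Troubetzkoy, *Does a billiard orbit determine its (polygonal) table?*, Fund. Math. 212 (2011), 129–144. Statement numbers refer to arXiv:0811.1094.
- **[BT2]** J. Bobok and S. Troubetzkoy, *Code and order in polygonal billiards*, Topology Appl. 159 (2012), 236–247.
- **[C+]** A. Calderon, S. Coles, D. Davis, J. Lanier and A. Oliveira, *How to hear the shape of a billiard table*, arXiv:1806.09644.
- **[DELS]** M. Duchin, V. Erlandsson, C. J. Leininger and C. Sadanand, *You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces*, Comment. Math. Helv. 96 (2021); arXiv:1804.05690.
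- **[FM]** G. Forni and N. Moll, *Cohomological equation for geodesic flows on flat surfaces*, arXiv:2510.18128.
- **[KMS]** S. Kerckhoff, H. Masur and J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986), 293–311.
- **[LY]** A. Lasota and J. A. Yorke, *On the existence of invariant measures for piecewise monotonic transformations*, Trans. Amer. Math. Soc. 186 (1973), 481–488.
- **[MT]** H. Masur and S. Tabachnikov, *Rational billiards and flat structures*, Handbook of Dynamical Systems, Vol. 1A, Elsevier, 2002.
- **[O]** OpenAI, *Ergodicity of triangular billiards with an irrational angle*, preprint, 25 September 2026, github.com/openai/math.
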